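\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fait}[theo]{Fact}
\newenvironment{demon}[1]{\par\medskip\noindent{\bf Proof #1: }}{\hfill$\square$\par\medskip}
\newenvironment{demo}{\par\medskip\noindent{\bf Proof: }}{\hfill$\square$\par\medskip}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\LL}{\mathcal L}
\newcommand{\fk}{\mathfrak}
\newcommand{\bs}{\backslash}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Equidistribution of unipotent orbits in homogeneous bundles over a geometrically finite manifold}
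\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove analogues of Ratner's theorems (equidistribution of orbits, classification of ergodic Radon measures, description of orbit closures) on homogeneous spaces of infinite volume. These spaces fibre, with fibres of finite volume, over a geometrically finite hyperbolic manifold whose cusps have maximal rank. The ambient connected Lie group is arbitrary, and the unipotent group is any lift of a horospherical group of the base. Over a surface, this accounts for all one-parameter unipotent flows.
\end{abstract}

\section*{Introduction}

Our aim is to describe the distribution of every orbit of a unipotent group, not necessarily horospherical, on a large class of homogeneous spaces of infinite volume.

In finite volume the picture is complete. After the work of Furstenberg \cite{Fu}, Dani \cite{Da1} and Dani--Smillie \cite{DS} on horocycle flows, Ratner \cite{Ra2,Ra3} proved that the ergodic probability measures of a unipotent flow are homogeneous, and that each orbit equidistributes towards one of them. Shah \cite{Sh1} extended the equidistribution to unipotent groups of higher dimension.

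In infinite volume, the comparable results concern horospherical groups. For a geometrically finite hyperbolic manifold, Burger \cite{Bu}, Roblin \cite{Ro} and Winter \cite{Wi} classified the invariant Radon measures: the only ergodic one living above the radial limit set is the Burger--Roblin measure. Schapira \cite{Sch} proved that on a surface every non-closed horocycle equidistributes towards it, in the ratio sense; see \cite{MS,MO1} for refinements and higher dimensions.

Much less is known for other unipotent groups. Mohammadi and Oh classified the joinings of two Burger--Roblin measures \cite{MO1} (see also \cite{Wa,Pa}). They also classified the conservative ergodic Radon measures of the diagonal horospherical action on $\Gamma_1\bs H\times\Gamma_2\bs H$, where $H$ is $PSL(2,\R)$ or $PSL(2,\mathbb C)$, $\Gamma_1$ is a cocompact lattice and $\Gamma_2$ is geometrically finite \cite{MO2}. Orbit closures are known for convex cocompact manifolds with Fuchsian ends \cite{MMO,LO}. To our knowledge, the equidistribution of individual orbits was open even in the setting of \cite{MO2}.

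Here is our framework. Let $k\ge1$, let $H=SO^\circ(k+1,1)$, and let $N=\{h_t,\ t\in\R^k\}$ be a horospherical subgroup. Throughout, $\Gamma_0\subset H$ is discrete, torsion free, Zariski dense and geometrically finite, and its cusps, if any, have maximal rank $k$. For $k=1$, this is any non-elementary, finitely generated, torsion free Fuchsian group. On $X_0=\Gamma_0\bs H$, let $\E$ (resp. $\E_R$) be the union of the $N$-orbits based at limit points (resp. radial limit points), and let $m$ be the Burger--Roblin measure. Let $\sigma_x(T)$ be the Patterson--Sullivan mass of the ball of radius $T$ in $xN$.

A \emph{homogeneous bundle} over $X_0$ is a quotient $X=\Gamma\bs G$, where $G$ is a connected Lie group with a surjective homomorphism $p:G\to H$, and $\Gamma$ is a discrete subgroup such that $p(\Gamma)=\Gamma_0$ and $\Gamma\cap\ker p$ is a lattice in $\ker p$. We write $\pi:X\to X_0$ for the projection. Examples are the products of $X_0$ with any homogeneous space of finite volume, and the torus bundles $(\Gamma_0\ltimes\Z^2)\bs(SL(2,\R)\ltimes\R^2)$ attached to thin subgroups of $SL(2,\Z)$.

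Let $U=\{u_t\}$ be the image of a continuous homomorphism $\R^k\to G$, with $\Ad u_t$ unipotent and $p(u_t)=h_t$. When $k=1$, every $\Ad$-unipotent one-parameter subgroup is of this form up to conjugacy and rescaling, unless it preserves the fibres, where Ratner's theorems apply. A \emph{sub-bundle} is a closed orbit $xL$ which is itself a homogeneous bundle over a finite cover of $X_0$. It carries a natural measure $m_{xL}$, which projects onto $m$ and is homogeneous along the fibres (paragraph \ref{sub}).

\medskip\noindent
{\bf Theorem \ref{equi} }{\em Let $x\in X$ with $\pi(x)\in\E_R$. There is a closed connected subgroup $L\supset U$ such that $xL$ is a sub-bundle and, for every continuous compactly supported function $f$ on $X$,
$$\frac1{\sigma_{\pi(x)}(T)}\int_{|t|\le T}f(xu_t)\,dt\longrightarrow\int f\,dm_{xL}\quad\text{as }T\to+\infty .$$}

Dividing two such limits gives a ratio theorem. The orbits which are not above $\E_R$ are either closed or confined to a homogeneous space of finite volume. We thus obtain the other two theorems of Ratner.

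\medskip\noindent
{\bf Theorem \ref{class} }{\em Every $U$-invariant ergodic Radon measure on $X$ is proportional to one of the following: a measure $m_{xL}$, where $xL$ is a sub-bundle and $U\subset L$; a homogeneous probability measure; the Lebesgue measure of a closed $U$-orbit. Every orbit closure is of the form $xL\cap\pi^{-1}\E$, or is homogeneous of finite volume, or is a closed $U$-orbit.}

\medskip
These statements rest on a classification of joinings, in which nothing at all is assumed about the second factor.

\medskip\noindent
{\bf Theorem \ref{join} }{\em Let $Y$ be the quotient of a connected Lie group by any discrete subgroup, with an $\Ad$-unipotent action $(u_t)$ of $\R^k$. Every measure on $X_0\times Y$ which is invariant and ergodic under $(h_t,u_t)$, and projects onto $m$, is the natural measure of a sub-bundle.}

\medskip
To prove it, we compare nearby generic orbits. This is Ratner's method \cite{Ra1,Ra2}, which Flaminio--Spatzier \cite{FS} and Mohammadi--Oh \cite{MO1} adapted to Patterson--Sullivan measures. Here a single comparison has two possible outcomes. Either it gives a unipotent symmetry of the fibres, which we remove by Ratner's theorem and induction, or it gives a homomorphism defined on the whole Lie algebra of $H$. No entropy argument is needed.

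Theorem \ref{equi} then follows the scheme of \cite{Sch}: no mass escapes, limit measures are classified, and the singular ones are excluded. The last step uses the linearization of Dani and Margulis \cite{DM}, which has to be extended to subgroups of infinite covolume. We do not treat cusps of intermediate rank, nor, when $k\ge2$, groups $U$ covering only part of $N$.

Section \ref{prel} gathers the facts we need on the base. Joinings are classified in section \ref{secjoin}, and equidistribution is proved in section \ref{secequi}. In section \ref{seccor} we deduce Theorem \ref{class}, and a version of Ratner's equidistribution theorem along very sparse sets of times.

\section{Preliminaries}\label{prel}

\subsection{Geometrically finite manifolds}

Groups act on the right. We write $L^\circ$ for the identity component of $L$, and $c$ for positive constants which may change from line to line.

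Let $\fk h=\fk v\oplus(\fk m\oplus\fk a)\oplus\fk n$ be the decomposition of the Lie algebra of $H$ into eigenspaces, for the eigenvalues $-1,0,1$, of a generator $\mathsf a$ of $\fk a$. We identify $\fk n$ with $\R^k$ and put $h_t=\exp t$, $a_s=\exp(s\mathsf a)$, and $v_r=\exp r$ for $r\in\fk v$. The group $MA$, where $M\simeq SO(k)$, acts on $\fk n$ by similarities $t\mapsto bt$. We denote by $B_T$ the closed ball of radius $T$ centred at $0$ in $\R^k$, and by $|I|$ the Lebesgue measure of a set $I$.

For $g\in H$, let $g^\pm$ be the endpoints of the geodesic $(ga_s)$. The point $g^+$ depends only on $gMAN$. Let $\Lambda$ be the limit set of $\Gamma_0$. The sets $\E$, $\E_R$ and $\E_P$ consist of the points $\Gamma_0g$ such that $g^+$ is respectively a limit point, a radial point, a parabolic point. Thus $\E=\E_R\sqcup\E_P$. The set $\Omega$ is defined by $g^\pm\in\Lambda$.

Let $\nu$ be the Patterson measure seen from an origin $o$, $\delta$ its dimension, and $\beta$ the Busemann cocycle. The measure $\nu$ has support $\Lambda$ and no atom. For $x=\Gamma_0g$, define a measure on $\R^k$ by
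$$d\sigma_x(t)=e^{\delta\beta_{(gh_t)^-}(o,\,gh_to)}\,d\nu\big((gh_t)^-\big),$$
and put $\sigma_x(T)=\sigma_x(B_T)$. It depends continuously on $x$, and $\sigma_{xh_t}$ is the translate of $\sigma_x$ by $-t$. If $x\in\Omega$, then $0\in\supp\sigma_x$.

The $\sigma_x$ are the conditional measures along $N$ of the Bowen--Margulis--Sullivan measure $m^{PS}$, which we normalize to be a probability. Replacing them by the Lebesgue measure gives $m$, whose support is $\E$. In particular, an $N$-invariant Borel set is $m$-null if and only if it is $m^{PS}$-null. In Hopf coordinates, the lifts of $m^{PS}$ and $m$ to $H$ are equivalent to $\nu\otimes\nu\otimes\mathrm{Haar}_{MA}$ and $\nu\otimes\mathrm{Haar}_{MAN}$. The measure $m^{PS}$ is ergodic under $A$, and $m$ is ergodic under $N$. We refer to \cite{Ro,Wi} for all this.

\begin{theo}[\cite{Sch,MS} for $k=1$, \cite{MO1} in general]\label{base}
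If $x\in\E_R$, then $\sigma_x(T)\to\infty$, and for all $f\in C_c(X_0)$,
$$\frac1{\sigma_x(T)}\int_{B_T}f(xh_t)\,dt\longrightarrow\int f\,dm .$$
\end{theo}

The assumption on the cusps gives the following non-concentration property.

\begin{theo}[\cite{DFSU}, \cite{KLW}]\label{good}
For every $d$ there are $c,\alpha>0$ such that, for all $x\in\E$, all balls $B$ centred on $\supp\sigma_x$, all nonzero polynomials $f$ of degree at most $d$ and all $\eps>0$,
$$\sigma_x(2B)\le c\,\sigma_x(B),\qquad
\sigma_x\{t\in B,\ |f(t)|\le\eps\sup_B|f|\}\le c\,\eps^\alpha\sigma_x(B).$$
\end{theo}

Indeed, $\nu$ is doubling and absolutely decaying by \cite[Theorem 1.9]{DFSU}, and such measures satisfy the polynomial estimate \cite[\S7]{KLW}. Since $g^+\in\Lambda$, one can choose the representative $g$ of $x$ so that the M\"obius map $t\mapsto(gh_t)^-$ has bounded distortion on $2B$. The estimates therefore pass to $\sigma_x$ with uniform constants; see also \cite{TW}. For fixed $x\in\E$ they apply, with other constants, to $B_T$ when $T$ is large.

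\subsection{Return times}

\begin{lem}\label{dom}
For every compact set $Q\subset X_0$ there are constants $c_Q$ and $c$ such that, for all $x\in\E$ and all Borel sets $I\subset\R^k$,
$$|\{t\in I,\ xh_t\in Q\}|\le c\,\sigma_x(I+B_{c_Q}).$$
\end{lem}

\begin{demo}
By continuity and compactness, there is $c_Q$ with $\sigma_y(c_Q)\ge1/c_Q$ for all $y\in Q\cap\E$. Take $y=xh_t$, integrate in $t$, and apply Fubini's theorem.
\end{demo}

\begin{lem}\label{spread}
Let $Q\subset X_0$ be compact and $T_n\to\infty$. Let $(x_n)$ be a sequence in $\Omega$, or a constant sequence in $\E$. Suppose that $I_n\subset\{t\in B_{T_n},\ x_nh_t\in Q\}$ and $\liminf|I_n|/\sigma_{x_n}(T_n)>0$. Then the set of cluster points of the sequences $t_n/T_n$, $t_n\in I_n$, lies in no proper analytic subset of the open ball of radius $2$.
\end{lem}

\begin{demo}
Suppose that it lies in such a subset $Z$. Cover $Z\cap B_1$ by finitely many compact pieces, near each of which $Z$ lies in the zero set of an analytic function $f$ vanishing to order at most $d$ at every point. Consider a ball of small radius $\eps$ centred near such a piece. On this ball, the Taylor polynomial of degree $d$ of $f$ at the centre has supremum at least $c\eps^d$, and differs from $f$ by $O(\eps^{d+1})$.

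By Theorem \ref{good} and Besicovitch's covering theorem, the $\eps^{d+1}$-neighbourhood $Z_\eps$ of $Z\cap B_1$ satisfies $\sigma_{x_n}(T_nZ_\eps)\le c\eps^\alpha\sigma_{x_n}(T_n)$. For large $n$, the set $T_nZ_\eps$ contains $I_n+B_{c_Q}$. This contradicts Lemma \ref{dom} if $\eps$ is small.
\end{demo}

Taking for $Z$ the unit sphere, and using Theorem \ref{base}, we get for $x\in\E_R$ and fixed $c$
\begin{equation}\label{folner}
|\{t\in B_{T+c}\setminus B_T,\ xh_t\in Q\}|=o(\sigma_x(T)),\qquad\sigma_x(T+c)\sim\sigma_x(T).
\end{equation}

The next lemma is the covering argument of \cite{DM,KLW}.

\begin{lem}\label{cover}
Let $x\in\E$ and $d\ge1$. There are $c,\alpha>0$ such that the following holds for large $T$, all $\lambda>1$ and all Borel sets $I\subset B_T$. Assume that for each $t\in I$ there is a polynomial map $f$ of degree at most $d$, with values in a normed space, such that
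$$\|f(t)\|\le1,\qquad\|f(0)\|>\lambda,\qquad\|f(s)\|\notin(1,\lambda]\ \text{ for all }s\in I .$$
Then $\sigma_x(I)\le c\lambda^{-\alpha}\sigma_x(T)$.
\end{lem}

\begin{demo}
For $t\in I\cap\supp\sigma_x$, let $B$ be the largest ball centred at $t$ on which $\|f\|\le\lambda$. It is contained in $B_{2T}$. We have $\sup_B\|f\|=\lambda$, and $\|f\|\le1$ on $I\cap B$. Theorem \ref{good}, applied to a linear form in $f$ realizing this supremum, gives $\sigma_x(I\cap B)\le c\lambda^{-\alpha}\sigma_x(B)$. We conclude by Besicovitch's theorem and the doubling property.
\end{demo}

\subsection{Sub-bundles}\label{sub}

Let $p:G\to H$ be a surjective homomorphism of connected Lie groups, with kernel $R$. Let $\Gamma\subset G$ be a discrete subgroup with $p(\Gamma)=\Gamma_0$, and $\pi:\Gamma\bs G\to X_0$ the projection. In this paragraph $\Gamma\cap R$ need not be a lattice.

Let $L$ be a closed connected subgroup with $p(L)=H$, and put $F=L\cap R$. The orbit $xL$ is a \emph{sub-bundle} if the stabilizer of $x$ in $L$ meets $F$ in a lattice, and projects onto a subgroup of finite index of the stabilizer of $\pi(x)$.

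Each fibre of $xL\to X_0$ is then a finite union of $F$-orbits of finite volume. Such orbits are properly embedded \cite[Theorem 1.13]{Rag}, hence so is $xL$. We give each fibre the $F$-invariant probability measure for which these orbits have equal masses, and integrate with respect to $m$. This defines $m_{xL}$. It is invariant under $L\cap p^{-1}N$, and its support is $xL\cap\pi^{-1}\E$.

\begin{lem}\label{supp}
Let $yL$ be a sub-bundle with $\pi(y)\in\E$. Let $L'$ be a closed subgroup containing every $l\in L$ close enough to $1$ such that $\pi(yl)\in\E$. Then $L\subset L'$.
\end{lem}

\begin{demo}
These elements $l$ include a neighbourhood of $1$ in $L\cap p^{-1}(MAN)$. Since $\Lambda$ has no isolated point, they also include elements outside this group which tend to $1$. So the Lie algebra of $L\cap L'$ strictly contains that of $L\cap p^{-1}(MAN)$, which is a maximal subalgebra of $\fk l$.
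\end{demo}

\section{Joinings of the Burger--Roblin measure}\label{secjoin}

In this section $G$ is any connected Lie group, $\Gamma$ any discrete subgroup, and $Y=\Gamma\bs G$. Let $\xi:\fk n\to\fk g$ be a linear map whose values commute and are $\ad$-nilpotent. Put $u_t=\exp\xi(t)$ and $\hat u_t=(h_t,u_t)$. A \emph{joining} is a $(\hat u_t)$-invariant measure on $X_0\times Y$ which projects onto $m$. Sub-bundles refer to the projection $H\times G\to H$.

\begin{theo}\label{join}
Every ergodic joining $\mu$ is of the form $m_{zL}$, where $zL$ is a sub-bundle of $X_0\times Y$ and $L$ contains all the $\hat u_t$.
\end{theo}

\subsection{Generic points and symmetries}

Write $\mu=\int\delta_x\otimes\mu_x\,dm(x)$. We choose the probability measures $\mu_x$ so that $\mu_{xh_t}=\mu_xu_t$ for all $t$ and all $x$ in an invariant conull set. The probability measure
$$\mu^{PS}=\int\delta_x\otimes\mu_x\,dm^{PS}(x)$$
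is then well defined, and has the same invariant null sets as $\mu$.

Let $f$ be a bounded Borel function vanishing outside $Q\times Y$, with $Q$ compact. Hochman's ratio ergodic theorem for balls of $\R^k$ \cite{Ho} and Theorem \ref{base} give, for $\mu$-almost every $z=(x,y)$,
\begin{equation}\label{hopf}
\frac1{\sigma_x(T)}\int_{B_T}f(z\hat u_t)\,dt\longrightarrow\int f\,d\mu .
\end{equation}
By (\ref{folner}), the set where this holds is invariant, so it is also conull for $\mu^{PS}$. We call $z$ \emph{generic} if $x\in\E_R$ and (\ref{hopf}) holds for all $f\in C_c(X_0\times Y)$.

The following form of Borel's density theorem is close to \cite[Proposition 2.1]{MO2}.

\begin{lem}\label{borel}
Let $\R^k$ act on a finite-dimensional real vector space $V$ by unipotent transformations. Every equivariant Borel map $X_0\times Y\to\mathbb P(V)$ is $\mu$-almost everywhere constant.
\end{lem}

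\begin{demo}
The orbits in $\mathbb P(V)$ are locally closed. By ergodicity, the map takes its values in one of them, which is isomorphic to $\R^k/E$ for a subspace $E$. Choose a relatively compact set of positive measure whose image in $\R^k/E$ is bounded. The return times of a typical point to this set stay within bounded distance of $E$. By (\ref{hopf}) and Lemma \ref{spread}, $E=\R^k$.
\end{demo}

Let $S$ be the closed subgroup of $MA\times G$ made of the pairs $(b,g)$ such that
\begin{equation}\label{norm}
\Ad(g)\xi(\zeta)=\xi(b\zeta)\quad\text{for all }\zeta\in\fk n,
\end{equation}
and such that the translate of $\mu$ by $(b,g)$ is proportional to $\mu$. For such a pair, $\mu_{xb}=\mu_xg$ almost everywhere. Let $C=(S\cap G)^\circ$; it commutes with the $u_t$ and preserves $\mu$. We denote the Lie algebras of $S$ and $C$ by $\fk s$ and $\fk c$.

Under (\ref{norm}) we have $(b,g)\hat u_t=\hat u_{bt}(b,g)$, and $b$ maps balls to balls. Comparing the limits (\ref{hopf}) at two points therefore gives:
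\begin{equation}\label{two}
\text{if (\ref{norm}) holds and both $z$ and $z(b,g)$ are generic, then }(b,g)\in S.
\end{equation}

\subsection{Proof when the fibres have a unipotent symmetry}

We prove Theorem \ref{join} by induction on $\dim G$. Suppose first that $\fk c$ contains a nonzero $\ad$-nilpotent element $W$. Almost every $\mu_x$ is invariant under the flow $\exp(\R W)$. By Ratner's measure classification \cite{Ra2}, for $\mu$-almost every $(x,y)$, the ergodic component of $\mu_x$ at $y$ is the invariant probability measure on a closed orbit $yJ_y$. Here $J_y$ is closed and connected, and contains the flow. By her countability theorem \cite{Ra2}, the groups $gJ_yg^{-1}$, where $y=\Gamma g$, belong to a fixed countable family.

Since $W$ commutes with $u_t$, we have $J_{yu_t}=u_{-t}J_yu_t$. By ergodicity and Lemma \ref{borel}, applied to an exterior power of $\fk g$, the group $J_y$ is almost everywhere equal to a fixed group $J$, normalized by the $u_t$. In particular $\mu_x$ is $J$-invariant.

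By countability, $y$ lies almost surely in a countable union of orbits of $G_1=N_G(J)^\circ$. As $u_t\in G_1$, ergodicity leaves a single orbit, which we identify with $\Gamma_1\bs G_1$. The group $\Gamma_1\cap J$ is a lattice in $J$. Hence $\Gamma_1J$ is closed, and its image $\Gamma_2$ in $G_2=G_1/J$ is discrete.

The image of $\mu$ in $X_0\times\Gamma_2\bs G_2$ is an ergodic joining, and $\dim G_2<\dim G$. By induction it is the measure of a sub-bundle $z_2L_2$. We recover $\mu$ from it by putting on each $J$-orbit its invariant probability measure. Thus $\mu=m_{zL}$, where $L$ is the preimage of $L_2$ in $H\times G_1$.

\subsection{Proof in the remaining case}

Until the end of section \ref{secjoin}, we assume that
\begin{equation}\label{core}
\fk c\text{ contains no nonzero $\ad$-nilpotent element.}
\end{equation}
The theorem then follows from three lemmas, without using the induction hypothesis.

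\begin{lem}\label{fibre}
Almost every $\mu_x$ is the average, with equal weights, of the invariant probability measures on finitely many closed $C$-orbits.
\end{lem}

\begin{lem}\label{hom}
The map $\xi$ extends to a Lie algebra homomorphism $\rho:\fk h\to\fk g$ whose image commutes with $\fk c$, and such that $(W,\rho(W))\in\fk s$ for all $W\in\fk m\oplus\fk a$.
\end{lem}

We also write $\rho$ for the corresponding homomorphism from the universal cover $\widetilde H$ to $G$. We denote by $\bar g$ the image in $H$ of $g\in\widetilde H$.

\begin{lem}\label{const}
There is a probability measure $\kappa$ on $Y$ such that $\mu_{\Gamma_0\bar g}=\kappa\rho(g)$ for almost every $g\in\widetilde H$, with respect to the lift of $m$.
\end{lem}

Let us admit them. The measure $\kappa$ is invariant under $\rho(\widetilde\Gamma_0)$, where $\widetilde\Gamma_0$ is the preimage of $\Gamma_0$. As $\rho(\widetilde H)$ commutes with $C$, the measure $\kappa$ is again an average on finitely many closed $C$-orbits. The group $\widetilde\Gamma_0$ permutes them, transitively by ergodicity of $\mu$. Put
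$$L=\{(\bar g,\,g'\rho(g)),\ g\in\widetilde H,\ g'\in C\}.$$
The group $F=L\cap G$ lies between $C$ and the stabilizer of $\kappa$, whose identity component is $C$. So $F$ is closed, and so is $L$. If $y\in\supp\kappa$ and $z=(\Gamma_0,y)$, then $zL$ is a sub-bundle and $\mu=m_{zL}$. This proves Theorem \ref{join}.

\subsection{Comparison of nearby orbits}

For $r\in\fk v$ and $\tau\in\fk n$ with $|r||\tau|$ small, the Bruhat decomposition gives
$$h_{-\tau}v_rh_t=b\,v_{r'},$$
where $t\in\fk n$, $b=b_r(\tau)\in MA$ and $r'\in\fk v$ are analytic in $(r,\tau)$. Conjugation by $A$ shows that $b_r(T\theta)=b_{Tr}(\theta)$. We rescale the norm of $\fk v$ so that, whenever $|r||\tau|\le4$, we have $|r'|\le2|r|$ and $b^{\pm1}$ is within $1/10$ of the identity of $\fk n$.

Differentiating, we find $d\tau=b\,dt$. Moreover $b\zeta$ is the $\fk n$-component of $\Ad(h_{-\tau}v_r)\zeta=\Ad(bv_{r'})\zeta$. Hence $b_r(\tau)$, as an endomorphism of $\fk n$, is a polynomial in $\tau$. Its differential at $0$ is $\zeta\mapsto[r,\zeta]$, and
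\begin{equation}\label{model}
\Ad(h_{-\tau}v_r)\zeta=b_r(\tau)\zeta+O(|r||\zeta|).
\end{equation}
Since $(gv_rh_t)^-=(gh_\tau)^-$, the measure $\sigma_{xv_r}$ is, up to a bounded density, the image of $\sigma_x$ under $\tau\mapsto t$ in this range. By the doubling property there is $c_0$ such that
\begin{equation}\label{comp}
\sigma_{xv_r}(2T)\le c_0\,\sigma_x(T)\quad\text{if }x\in\Omega\text{ and }|r|T\le1 .
\end{equation}

Now let $g\in G$ and $q(\tau)=u_{-\tau}gu_t$. For every $z\in X_0\times Y$,
$$z\,(v_r,g)\,\hat u_t=z\,\hat u_\tau\,(bv_{r'},q(\tau)).$$
The displacement $q$ is governed by a polynomial $P:\fk n\to\mathrm{Hom}(\fk n,\fk g)$ of bounded degree,
$$P(\tau)\zeta=\Ad(u_{-\tau}g)\xi(\zeta)-\xi(b_r(\tau)\zeta).$$
Indeed, a direct computation gives
\begin{equation}\label{ode}
dq\,q^{-1}=P(\tau)\circ b^{-1},\qquad q(0)=g,\qquad\Ad(q)\xi(\zeta)=\xi(b\zeta)+P(\tau)\zeta .
\end{equation}
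Let $T(r,g)\in(0,+\infty]$ be the supremum of the $T$ such that $|r|T\le1$ and $T\sup_{B_T}\|P\|\le1$. It tends to infinity as $(r,g)\to(0,1)$.

Fix a compact set $Q\subset X_0$ with $m(Q)>0$. Fix a compact set $Q'$ containing $Qbv_{r'}$ for all $b$ as above and $|r'|\le1$. Choose $\eps_0>0$ with $(2+2^{k+1}c_0)\eps_0\le m(Q)/4$, and a compact set $K\subset Q'\times Y$ of generic points such that $K^*=(Q'\times Y)\setminus K$ has measure less than $\eps_0$.

We call a compact set $\U\subset\Omega\times Y$ of generic points \emph{uniform} if there is $T_0$ such that, for all $z=(x,y)\in\U$ and $T\ge T_0$,
$$|\{t\in B_T,\ xh_t\in Q\}|\ge\tfrac12m(Q)\sigma_x(T),\qquad
|\{t\in B_T,\ z\hat u_t\in K^*\}|\le2\eps_0\,\sigma_x(T).$$
By (\ref{hopf}) and Egorov's theorem, there are uniform sets of $\mu^{PS}$-measure arbitrarily close to $1$.

\begin{fait}\label{drift}
Let $z_n$ and $z'_n=z_n(v_{r_n},g_n)$ belong to a uniform set, with $(r_n,g_n)\to(0,1)$ and $T_n=T(r_n,g_n)<\infty$. Along a subsequence, $T_nr_n$ converges to some $\varrho\ne0$. Moreover there is $W\in\fk g$ such that
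$$\big([\varrho,\zeta],[W,\xi(\zeta)]\big)\in\fk s\quad\text{for all }\zeta\in\fk n .$$
\end{fait}

\begin{demo}
Let $P_n$ and $q_n$ be the maps attached to $(r_n,g_n)$. After extraction, $T_nr_n\to\varrho$ and the polynomials $T_nP_n(T_n\theta)$ converge to a polynomial $P_\infty(\theta)$. By the definition of $T_n$, if $\varrho=0$ then $P_\infty\ne0$. By (\ref{ode}), $q_n(T_n\theta)$ converges uniformly on $B_2$ to an analytic map $q_\infty$ with
$$dq_\infty\,q_\infty^{-1}=P_\infty(\theta)\circ b_\varrho(\theta)^{-1},\qquad q_\infty(0)=1 .$$
Since $P_n=O(1/T_n)$ on $B_{T_n}$, the pair $(b_\varrho(\theta),q_\infty(\theta))$ satisfies (\ref{norm}) for $\theta\in B_1$.

Write $z_n=(x_n,y_n)$. Let $I_n$ be the set of $\tau\in B_{T_n}$ such that $z_n\hat u_\tau$ and $z'_n\hat u_t$ both lie in $K$. If $x_nh_\tau\in Q$, these two points lie in $Q'\times Y$. The map $\tau\mapsto t$ sends $B_{T_n}$ into $B_{2T_n}$, with Jacobian at least $2^{-k}$. Uniformity and (\ref{comp}) thus give
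$$|I_n|\ge\big(\tfrac12m(Q)-2\eps_0-2^{k+1}c_0\eps_0\big)\sigma_{x_n}(T_n)\ge\tfrac14m(Q)\,\sigma_{x_n}(T_n).$$

Let $\theta$ be a cluster point of a sequence $\tau_n/T_n$ with $\tau_n\in I_n$. By compactness, $K$ contains two points $z$ and $z(b_\varrho(\theta),q_\infty(\theta))$. By (\ref{two}),
\begin{equation}\label{inS}
(b_\varrho(\theta),q_\infty(\theta))\in S .
\end{equation}
As $S$ is a closed subgroup, (\ref{inS}) defines an analytic subset of the open ball of radius $2$. By Lemma \ref{spread}, it holds on the whole ball.

Let $\fk z$ be the centralizer of $\xi(\fk n)$ in $\fk g$. Write $g_n=\exp(W_n)\exp(Z_n)$, with $Z_n\in\fk z$ and $W_n$ in a fixed complement, both small. Then $P_n(0)\zeta=[W_n,\xi(\zeta)]+O(\|W_n\|^2|\zeta|)$, so $\|P_n(0)\|\asymp\|W_n\|$. After extraction $T_nW_n$ has a limit $W$, and $P_\infty(0)\zeta=[W,\xi(\zeta)]$. Differentiating (\ref{inS}) at $0$ gives the announced relation.

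It remains to exclude $\varrho=0$. In that case, differentiating (\ref{inS}) shows that $P_\infty(\theta)\zeta\in\fk c\subset\fk z$ for all $\theta\in B_1$ and all $\zeta$. The subspace $\xi(\fk n)+[\xi(\fk n),\fk g]$ contains $P_n(\tau)\zeta-P_n(0)\zeta$ and $P_\infty(0)\zeta$. Hence it contains $P_\infty(\theta)\zeta$, and we can write
$$P_\infty(\theta)\zeta=\xi(\zeta_0)+Z,\qquad Z=\sum_i[\xi(\zeta_i),V_i]\in\fk z .$$
For $j\ge1$, the operator $(\ad Z)^j=\sum_i[\ad\xi(\zeta_i),\,\ad V_i\,(\ad Z)^{j-1}]$ has trace zero. So $Z$ is $\ad$-nilpotent, and so is $P_\infty(\theta)\zeta$. By (\ref{core}), $P_\infty=0$, a contradiction.
\end{demo}

Fact \ref{drift} has the following consequence. Let $z$ and $z(v_r,g)$ belong to a uniform set $\U$, with $(r,g)$ close enough to $(0,1)$, depending on $\U$. If $r=0$, then $T(0,g)=\infty$, so $g$ centralizes $\xi(\fk n)$, and $g\in C$ by (\ref{two}). If $r\ne0$, then $|r|T(r,g)$ is bounded below. Since $P$ has bounded degree, this gives a constant $c=c(\U)$ with
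\begin{equation}\label{bowen}
\|P(\tau)\|\le c|r|\quad\text{for }|\tau|\le1/|r| .
\end{equation}

\begin{demon}{of Lemma \ref{fibre}}
By the case $r=0$, each fibre $\U_x$ of a uniform set, being compact, meets only finitely many $C$-orbits. Therefore $\mu_x(yC)>0$ for $\mu^{PS}$-almost every $(x,y)$. This function of $(x,y)$ is invariant, because $C$ commutes with $u_t$. So it is $\mu$-almost everywhere equal to a positive constant. As $\mu_x$ is $C$-invariant, the lemma follows.
\end{demon}

\begin{demon}{of Lemma \ref{hom}}
Take a uniform set of positive measure. The conditional measures of $m^{PS}$ along $\exp\fk v$ have no atom. So the projection of our set to $X_0$ contains infinitely many points of some compact piece of an orbit of $\exp\fk v$. By compactness, we obtain pairs as in Fact \ref{drift} with $r_n\ne0$.

We work in $\hat{\fk g}=\fk h\oplus\fk g$. Let $\hat{\fk n}$ be the graph of $\xi$; it is abelian and normalized by $\fk s$. Fact \ref{drift} provides $\hat W=(\varrho,W)$ with $\varrho\ne0$ and $[\hat W,\hat{\fk n}]\subset\fk s$.

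Choose $\zeta\in\fk n$ with $[\varrho,\zeta]=\mathsf a$, and put $\hat\zeta=(\zeta,\xi(\zeta))$ and $\hat{\mathsf a}=[\hat W,\hat\zeta]\in\fk s$. Then $\ad\hat{\mathsf a}$ is the identity on $\hat{\fk n}$, and $\hat{\mathsf a}\in[\hat\zeta,\hat{\fk g}]$. By Morozov's lemma \cite[Chapter III, \S11]{Ja}, $\hat\zeta$ and $2\hat{\mathsf a}$ belong to an $\fk{sl}_2$-triple. Hence $\hat{\fk g}$ is the sum of the eigenspaces $\hat{\fk g}_j$ of $\ad\hat{\mathsf a}$, with $j\in\frac12\Z$, and $(\ad\hat\zeta)^{2j}$ is injective on $\hat{\fk g}_{-j}$ for $j\ge0$.

The subalgebra $\fk s$ is graded. Its elements of nonzero weight lie in $\fk c$ and are $\ad$-nilpotent. By (\ref{core}), $\fk s\subset\hat{\fk g}_0$. Put
$$\fk l_-=\{Z\in\hat{\fk g}_{-1},\ [Z,\hat{\fk n}]\subset\fk s\}.$$
This space is normalized by $\fk s$. It contains the component of weight $-1$ of $\hat W$, which projects to $\varrho$.

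For $Z\in\fk l_-$, we have $(\ad\hat\zeta)^2Z\in\hat{\fk n}$ and $(\ad\hat\zeta)^3Z=0$. By the Leibniz rule, $(\ad\hat\zeta)^4$ vanishes on $[\fk l_-,\fk l_-]\subset\hat{\fk g}_{-2}$. So $\fk l_-$ is abelian, and $\fk l=\fk l_-\oplus\fk s\oplus\hat{\fk n}$ is a subalgebra.

The projection $\fk l\to\fk h$ is onto, since $\fk n$ and $\varrho$ generate $\fk h$. Its kernel is $\fk c$: indeed, if $Z\in\fk l_-\cap\fk g$, then $[\hat\zeta,Z]\in\fk c$, so $(\ad\hat\zeta)^2Z=0$ and $Z=0$. Being an ideal of weight $0$, the algebra $\fk c$ commutes with $\fk l_-$ and $\hat{\fk n}$.

The subalgebra generated by $\fk l_-$ and $\hat{\fk n}$ is therefore a central extension of $\fk h$. It is perfect, since it contains $\hat{\mathsf a}$. As $\fk h$ is semisimple, it is isomorphic to $\fk h$. It is the graph of the required homomorphism.
\end{demon}

\begin{demon}{of Lemma \ref{const}}
Let $\widetilde H^+$ be the connected subgroup of $\widetilde H$ with Lie algebra $\fk m\oplus\fk a\oplus\fk n$. By Lemma \ref{hom}, the map $\Phi(g)=\mu_{\Gamma_0\bar g}\,\rho(g)^{-1}$ is almost everywhere invariant under each element of $\widetilde H^+$. After a modification on an $N$-invariant null set, which does not change $\mu^{PS}$, it is a function on $\widetilde H/\widetilde H^+$. This space is the universal cover of the sphere at infinity. Put $\alpha_s=\rho(a_s)$. It remains to treat the direction $\fk v$.

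\emph{Step 1.} We show that there is $\eps_1>0$ with the following property. Let $0<|r_0|\le\eps_1$, $s_n\to+\infty$ and $r_n=e^{-s_n}r_0$. If $g_n\to1$ and the pairs $(r_n,g_n)$ satisfy (\ref{bowen}) for some constant $c$, then
\begin{equation}\label{conj}
\alpha_{-s_n}\,g_n\,\alpha_{s_n}\longrightarrow\rho(v_{r_0}).
\end{equation}

We drop the index $n$ on $r$ and $g$. By (\ref{model}), the pair $(r,\rho(v_r))$ also satisfies (\ref{bowen}). So, for a unit vector $\zeta$, the difference $D=\Ad(g)\xi(\zeta)-\Ad(\rho(v_r))\xi(\zeta)$ satisfies $\Ad(u_{-\tau})D=O(|r|)$ for $|\tau|\le1/|r|$. Taking Taylor coefficients, we see that each monomial of degree $l$ in $\ad\xi(\fk n)$ sends $D$ to $O(|r|^{1+l})$.

Decompose $\fk g$ into irreducible $\fk h$-modules. In a module where the top weight of $\mathsf a$ is $j$, the vectors killed by $\fk n$ are those of weight $j$. Hence the component of $D$ of weight $i$ in this module is $O(|r|^{1+j-i})$. The operator $e^s\Ad(\alpha_{-s})$ multiplies it by $e^{(1-i)s}$. For $0\le s\le s_n$ we have $e^s\le1/|r|$, so the result is $O(|r|^j+|r|)$. In a nontrivial module, $j\ge1/2$. If $\Pi$ denotes the projection onto the sum of the nontrivial modules, we obtain
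\begin{equation}\label{small}
e^s\Ad(\alpha_{-s})\,\Pi D=O(|r|^{1/2})\quad\text{uniformly for }0\le s\le s_n .
\end{equation}

The centralizer $\fk z$ of $\xi(\fk n)$ is the sum of the top weight spaces, so its weights are nonnegative. Let $\fk w$ be the sum of the other weight spaces; it contains $\rho(\fk v)$. The map $\Psi(W)=\Pi\circ\Ad(\exp W)\circ\xi$ has injective differential at $0\in\fk w$. So it is a bi-Lipschitz embedding on some ball of radius $2\eps_2$ in $\fk w$. Choose $\eps_1\le1$ such that $|r_0|\le\eps_1$ implies $\|\rho(r_0)\|\le\eps_2$.

Write $g=\exp(W)\exp(Z)$ with $W\in\fk w$ and $Z\in\fk z$ small, and put $W_s=\Ad(\alpha_{-s})W$. We have $\Psi(W_s)=e^s\Ad(\alpha_{-s})\Psi(W)$, and likewise for $\rho(r)$ in place of $W$. So (\ref{small}) reads
$$\Psi(W_s)-\Psi(\rho(e^sr))=O(|r|^{1/2}).$$
As long as $\|W_s\|\le2\eps_2$, this gives $W_s-\rho(e^sr)=O(|r|^{1/2})$. By continuity in $s$, for large $n$ the vector $W_s$ stays in the ball for all $s\le s_n$. Hence $W_{s_n}\to\rho(r_0)$. Finally $\Ad(\alpha_{-s_n})Z\to0$, because the weights of $\fk z$ are nonnegative. This proves (\ref{conj}).

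\emph{Step 2.} For each $\eta\in\{1/2,1/3,\dots\}$, choose a uniform set $\U$ of measure greater than $1-\eta/4$. By Lusin's theorem, there is a compact set $\Omega_\eta\subset\Omega$ with $m^{PS}(\Omega_\eta)>2/3$, on which $x\mapsto\mu_x$ is continuous and $\mu_x(\U_x)\ge1-\eta$. Let $\mathcal G$ be the set of points whose backward $A$-orbit spends asymptotically more than $2/3$ of its time in each $\Omega_\eta$. It is $A$-invariant and conull for $m^{PS}$. We claim that
\begin{equation}\label{vequi}
\mu_{xv_{r_0}}=\mu_x\,\rho(v_{r_0})\quad\text{whenever $x$ and $xv_{r_0}$ lie in }\mathcal G .
\end{equation}

Using $A$, we may assume that $0<|r_0|\le\eps_1$. Fix $\eta$. There are times $s_n\to+\infty$ such that $x_n=xa_{-s_n}$ and $x'_n=xv_{r_0}a_{-s_n}=x_nv_{r_n}$ both lie in $\Omega_\eta$. After extraction, $\mu_{x_n}$ and $\mu_{x'_n}$ converge to the same probability measure. They can thus be coupled by pairs $(y,yg)$ with $g\to1$ in probability.

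With probability at least $1-2\eta-o(1)$, the points $(x_n,y)$ and $(x'_n,yg)$ lie in $\U$ and satisfy (\ref{bowen}). Translating by $\alpha_{s_n}$ gives a coupling of $\mu_x$ and $\mu_{xv_{r_0}}$, whose displacement is $\alpha_{-s_n}g\alpha_{s_n}$. By Step 1, the integrals of any $f\in C_c(Y)$ against the two sides of (\ref{vequi}) differ by at most $4\eta\|f\|_\infty$. Letting $\eta\to0$ proves the claim.

\emph{Step 3.} As $r$ runs through $\fk v$, the point $(gv_r)^+$ runs through the sphere minus $g^-$. By (\ref{vequi}) and the product structure of $m^{PS}$, for $\nu$-almost every $\omega$, the function $\Phi$ is almost everywhere constant on each component of the preimage of the sphere minus $\omega$. If $k\ge2$ we are done. If $k=1$, we use two such points $\omega$, which cut the circle into two arcs of positive measure.
\end{demon}

\section{Equidistribution in a homogeneous bundle}\label{secequi}

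We return to a homogeneous bundle $X=\Gamma\bs G$ and to the group $U=\{u_t=\exp\xi(t)\}$ of the introduction. We put $R=\ker p$ and $\sigma_x=\sigma_{\pi(x)}$. For $x\in\pi^{-1}\E_R$ and large $T$, we study the measures
$$M_{T,x}(f)=\frac1{\sigma_x(T)}\int_{B_T}f(xu_t)\,dt .$$

\begin{theo}\label{equi}
Let $x\in\pi^{-1}\E_R$. There is a sub-bundle $xL$, with $U\subset L$, such that $M_{T,x}(f)\to m_{xL}(f)$ for all $f\in C_c(X)$. The measure $m_{xL}$ is ergodic under $U$.
\end{theo}

Let $\LL$ be the family of subgroups $L$ such that $\Gamma\bs\Gamma L$ is a sub-bundle and $\Ad L$ lies in the Zariski closure of $\Ad(\Gamma\cap L)$ in $GL(\fk g)$. For $L\in\LL$, fix a nonzero vector $w_L$ in the line $\bigwedge^{\dim L}\fk l\subset\bigwedge^{\dim L}\fk g$.

Let $X_L$ be the set of points $y=\Gamma g\in\pi^{-1}\E$ such that the group $L_y=g^{-1}Lg$ contains $U$ and $yU$ is dense in $yL_y\cap\pi^{-1}\E$. It is a $U$-invariant Borel set. The proof rests on four lemmas.

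\begin{lem}\label{nondiv}
Let $x\in\pi^{-1}\E_R$, let $Q\subset X_0$ be compact, and $\eps>0$. There is a compact set $K\subset X$ such that $M_{T,x}(\pi^{-1}Q\setminus K)\le\eps$ for all large $T$.
\end{lem}

\begin{lem}\label{ergo}
Every $U$-invariant ergodic measure on $X$ which projects onto $m$ is the measure of a sub-bundle $\Gamma\bs\Gamma Lg$, with $L\in\LL$ and $U\subset g^{-1}Lg$. In particular it is carried by $X_L$.
\end{lem}

\begin{lem}\label{discrete}
The family $\LL$ is countable. For $L\in\LL$, the orbit $\Ad(\Gamma)w_L$ has finitely many points in any bounded set.
\end{lem}

\begin{lem}\label{avoid}
Let $x\in\pi^{-1}\E_R$, and assume that no subgroup $L'$ with $U\subset L'\ne G$ makes $xL'$ a sub-bundle. Then every vague limit $\mu$ of $M_{T,x}$, as $T\to\infty$, satisfies $\mu(X_L)=0$ for all $L\in\LL\setminus\{G\}$.
\end{lem}

Let us deduce the theorem. Choose $L\supset U$ of minimal dimension such that $xL$ is a sub-bundle. Then $xL$ is a homogeneous bundle over a finite cover of $X_0$, and this cover has the same measures $\sigma_x$. So we may assume that $L=G$, and Lemma \ref{avoid} applies.

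By Theorem \ref{base} and Lemma \ref{nondiv}, the family $(M_{T,x})$ is vaguely relatively compact, and every limit $\mu$ projects onto $m$. By (\ref{folner}), $\mu$ is $U$-invariant. As $m$ is ergodic, the ergodic components of $\mu$, suitably normalized, also project onto $m$. By Lemmas \ref{ergo}, \ref{discrete} and \ref{avoid}, almost all of them are equal to $m_X$. Hence $\mu=m_X$, and $m_X$ is ergodic. This proves Theorem \ref{equi}.

\begin{demon}{of Lemma \ref{nondiv}}
The action of $G$ on the quotient of $\fk g$ by its largest amenable ideal gives a surjection $G\to H\times G'$. Its first component is $p$, and $G'$ is adjoint semisimple without compact factor. The image of $\Gamma\cap R$ in $G'$ is a lattice, and the induced map between the quotients of $R$ and $G'$ is proper; see \cite[\S6]{BQ}. The projection of $\Gamma$ to $G'$ normalizes this lattice. The normalizer $\Gamma'$ is again a lattice, so we get a proper equivariant map $X\to X_0\times\Gamma'\bs G'$.

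Let $y$ be the image of $x$ in $\Gamma'\bs G'$. By Lemma \ref{dom}, it is enough to find, for each $\eps$, a compact set $K'$ such that
$$\sigma_x\{t\in B_T,\ yu_t\notin K'\}\le\eps\,\sigma_x(T)\quad\text{for large }T.$$
Passing to a finite cover, we may treat each irreducible factor separately. By Margulis' arithmeticity theorem \cite{Ma}, a non-compact factor is arithmetic or of rank one.

An arithmetic factor maps properly and equivariantly, after a finite cover, into some $SL(n,\Z)\bs SL(n,\R)$. The estimate is then the non-divergence theorem of Kleinbock, Lindenstrauss and Weiss \cite[Theorem 4.3]{KLW}. Its hypotheses are the two inequalities of Theorem \ref{good}, together with a positive lower bound for the covolumes of the subgroups of one fixed lattice of $\R^n$.

In rank one, the structure of the cusps \cite{GR,Da2} provides a discrete $\Gamma'$-invariant set $\mathcal D$ of nonzero vectors in a representation, and $\eta_0>0$, with two properties. First, each $g^{-1}\mathcal D$ contains at most one vector of norm at most $\eta_0$, up to sign. Second, for each $\eta>0$, the points $\Gamma'g$ for which $g^{-1}\mathcal D$ has no vector of norm less than $\eta$ form a compact set $K_\eta$. Write $y=\Gamma'g$, and decrease $\eta_0$ so that $g^{-1}\mathcal D$ has no vector of norm at most $\eta_0$. Lemma \ref{cover} applies to $I=\{t\in B_T,\ yu_t\notin K_\eta\}$, with $f(s)=\eta^{-1}(gu_s)^{-1}w$, $w\in\mathcal D$, and $\lambda=\eta_0/\eta$. It gives the estimate for small $\eta$.
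\end{demon}

\begin{demon}{of Lemma \ref{ergo}}
The image of the measure under $y\mapsto(\pi(y),y)$ is an ergodic joining on $X_0\times X$. By Theorem \ref{join}, it is the measure of a sub-bundle $z\hat L$. Its support lies in the graph of $\pi$, which is a properly embedded orbit of the graph of $p$. By Lemma \ref{supp}, $\hat L$ is contained in the graph of $p$. So our measure is $m_{yL'}$, for a sub-bundle $yL'$ of $X$ with $U\subset L'$.

Let $\Delta$ be the stabilizer of $y$ in $L'$. By Chevalley's theorem, the Zariski closure of $\Ad\Delta$ is the stabilizer of a line $\ell$ in an algebraic representation of $GL(\fk g)$. The map $yl\mapsto\Ad(l)^{-1}\ell$ is well defined, continuous and equivariant on $yL'$. By Lemma \ref{borel} it is constant on the support of $m_{yL'}$. By Lemma \ref{supp}, $L'$ fixes this constant line, which is therefore $\ell$. Thus $gL'g^{-1}\in\LL$ if $y=\Gamma g$. Finally, by ergodicity, almost every orbit is dense in the support.
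\end{demon}

\begin{demon}{of Lemma \ref{discrete}}
Fix a left-invariant Riemannian metric on $G$. We use the following result of Dani and Margulis \cite[Theorem 5.1]{DM}: \emph{when $J$ ranges over the closed connected subgroups of $G$ for which $\Gamma\bs\Gamma J$ is closed with Riemannian volume at most a given constant, the groups $\Gamma\cap J$ are finite in number.}

Note first that if $\gamma\in\Gamma$ normalizes $L\in\LL$, then
\begin{equation}\label{sign}
\Ad(\gamma)w_L=\pm w_L .
\end{equation}
Indeed, $\gamma$ normalizes $F=L\cap R$ and its lattice $\Gamma\cap F$, so it preserves the Haar measure of $F$. It acts with determinant $1$ on $\fk l/\fk f\simeq\fk h$.

\emph{Step 1.} Let $\Delta$ be a subgroup of $\Gamma$. Let $\LL(\Delta)$ be the set of $L\in\LL$ containing $\Delta$ such that $\Delta\cap R$ is a lattice in $F=L\cap R$, and $\Ad L$ lies in the Zariski closure of $\Ad\Delta$. We claim that $\LL(\Delta)$ is countable, and that only finitely many of its elements have $\vol((\Delta\cap R)\bs F)$ below a given bound.

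By Zariski density, the elements of $\LL(\Delta)$ normalize one another. So they are normal in the closed subgroup $G_1$ which they generate, and so is their intersection $J$. The group $p(J)$ is normal in $H$, and contains $p(\Delta)$, which is nontrivial. Hence $p(J)=H$.

Consequently $L/J\simeq F/(J\cap R)$. This group has finite Haar measure, since $J\cap R$ contains a lattice of $F$. So the $L/J$ are compact connected normal subgroups of $G_1/J$. For reasons of dimension, they all lie in one compact connected subgroup $G_2$, the product of finitely many of them.

Give $G_1/J\simeq(G_1\cap R)/(J\cap R)$ the quotient metric. Then
$$\vol\big((\Delta\cap R)\bs F\big)=\vol\big((\Delta\cap R)\bs(J\cap R)\big)\cdot\vol(L/J).$$
A closed connected normal subgroup of $G_2$ is the product of some simple factors and of a subtorus of the centre. There are countably many such subgroups, and finitely many of bounded volume. This proves the claim.

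\emph{Step 2.} Let $L\in\LL$, and let $H_0$ be a maximal compact subgroup of $H$. The group $L^{(0)}=L\cap p^{-1}H_0$ is connected, because $H/H_0$ is simply connected. As $\Gamma_0$ is torsion free, $\Gamma\cap L^{(0)}=\Gamma\cap F$, and this is a lattice in $L^{(0)}$. Lattices in connected Lie groups are finitely generated, and so is $p(\Gamma\cap L)$. Hence $\Gamma\cap L$ is finitely generated. Since $L\in\LL(\Gamma\cap L)$, Step 1 shows that $\LL$ is countable.

\emph{Step 3.} Choose a subgroup $\Gamma_1$ of finite index in $\Gamma\cap L$ such that $\Ad\Gamma_1$ is net \cite[Theorem 6.11]{Rag}. For $g\in\Gamma_1$, the group generated by $\Ad g$ has connected Zariski closure, so all nontrivial powers of $\Ad g$ generate the same closure. Choose $g_1,\dots,g_q\in\Gamma_1$ whose projections are loxodromic and generate $p(\Gamma_1)$.

Let $H_i$ be the conjugate of $MA$ containing $p(g_i)$, and put $L^{(i)}=(L\cap p^{-1}H_i)^\circ$. The cyclic group $p(\Gamma\cap L)\cap H_i$ is cocompact in $H_i$. So $\Gamma\cap L^{(i)}$ is a lattice in $L^{(i)}$, and a nontrivial power of $g_i$ lies in $(\Gamma\cap L^{(i)})(\Gamma\cap F)$.

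Let $\Delta_0$ be the group generated by the $\Gamma\cap L^{(i)}$, $0\le i\le q$. The Zariski closure of $\Ad\Delta_0$ contains $\Ad(\Gamma\cap F)$ and the $\Ad g_i$. It therefore contains $\Ad\Gamma_1$, hence the connected group $\Ad L$. Thus $L\in\LL(\Delta_0)$.

\emph{Step 4.} Suppose that the vectors $\Ad(\gamma_n)w_L$ are bounded and pairwise distinct up to sign. Since $p(\Gamma\cap L)$ has finite index in $\Gamma_0$, we may assume by (\ref{sign}) that $\gamma_n\in\Gamma\cap R$.

Let $J$ be $F$ or one of the $L^{(i)}$, and let $w_J$ be the corresponding exterior vector. Then $\fk j=\fk l\cap dp^{-1}(\fk h')$ for a subalgebra $\fk h'$ of $\fk h$. Write $w_L=w_J\wedge w'$. As $\Ad(\gamma_n)$ acts trivially on $\fk g/dp^{-1}(\fk h')$, the projection of $\Ad(\gamma_n)w'$ to the top exterior power of this quotient is a fixed nonzero vector. It follows that
$$\|\Ad(\gamma_n)w_J\|\le c\,\|\Ad(\gamma_n)w_L\| .$$
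The covolume of $\Gamma\cap\gamma_nJ\gamma_n^{-1}$ in $\gamma_nJ\gamma_n^{-1}$ is proportional to the left-hand side. So it is bounded.

By the theorem of Dani and Margulis, after extraction, the groups $\Gamma\cap\gamma_nL^{(i)}\gamma_n^{-1}$ do not depend on $n$. Neither does $\Delta=\gamma_n\Delta_0\gamma_n^{-1}$. The groups $\gamma_nL\gamma_n^{-1}$ thus belong to $\LL(\Delta)$, with fibres of bounded volume. By Step 1 they are finite in number. This contradicts (\ref{sign}).
\end{demon}

\begin{demon}{of Lemma \ref{avoid}}
Call \emph{representatives} of $y=\Gamma g$ the vectors $\pm\Ad(\gamma g)^{-1}w_L$, $\gamma\in\Gamma$. Each of them spans the top exterior power of the Lie algebra of a conjugate $L'$ of $L$, and $yL'$ is a sub-bundle. Consider the linear map $\vartheta(w)=(w\wedge\xi(\zeta_i))_{i\le k}$, where $(\zeta_i)$ is a basis of $\fk n$. The representative $w$ lies in $\ker\vartheta$ if and only if $U\subset L'$, and then $U$ fixes $w$. By assumption, $x$ has no representative in $\ker\vartheta$.

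A point $y\in X_L$ has exactly one representative $w_y$ in $\ker\vartheta$, up to sign. Indeed, if $U\subset L'$, the properly embedded orbit $yL'$ contains $\overline{yU}=yL_y\cap\pi^{-1}\E$. By Lemma \ref{supp} and equality of dimensions, $L'=L_y$. We conclude by (\ref{sign}).

Suppose that $\mu(X_L)>0$. Choose a compact set $K\subset X_L$ with $\mu(K)>0$, on which $\|w_y\|<c_1$ for some constant $c_1$. Let $Q$ be a compact neighbourhood of $\pi(K)$, and put $K'=\{yu_t,\ y\in K,\ t\in B_{c_Q}\}$. This is a compact subset of $X_L$ on which the same bound holds. For $\eta>0$, define the norm
$$\|w\|_\eta=\max\big(\|w\|/c_1,\ \|\vartheta(w)\|/\eta\big).$$

Fix $\lambda>1$. By Lemma \ref{discrete}, if $\eta$ is small enough, then:
\begin{enumerate}
\item every representative $w$ of $x$ satisfies $\|w\|_\eta>\lambda$;
\item for $y\in K'$, the only representatives with $\|w\|_\eta\le\lambda$ are $\pm w_y$.
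\end{enumerate}
The first point is clear. If the second failed, there would be points $y_n=\Gamma g_n\in K'$ with $g_n\to g$, and bounded representatives $w_n\ne\pm w_{y_n}$ with $\vartheta(w_n)\to0$. By Lemma \ref{discrete}, after extraction, $\Ad(g_n)w_n$ and $\Ad(g_n)w_{y_n}$ would be constant. The point $\Gamma g\in K'$ would then have two representatives in $\ker\vartheta$, distinct up to sign, which is impossible.

We have $\|w_y\|_\eta<1$ on $K'$. So, by Lemma \ref{discrete} again, $K'$ has an open neighbourhood $O'$ in which every point has a representative with $\|w\|_\eta\le1$, and none with $\|w\|_\eta\in(1,\lambda]$.

The representatives of $xu_s$ are the vectors $\Ad(u_{-s})w$, where $w$ is a representative of $x$. They are polynomial in $s$. Lemma \ref{cover} therefore gives, for large $T$,
$$\sigma_x\{t\in B_T,\ xu_t\in O'\}\le c\lambda^{-\alpha}\sigma_x(T).$$
Let $O$ be the set of points $y$ above the interior of $Q$ such that $yu_t\in O'$ for all $t\in B_{c_Q}$. It is an open neighbourhood of $K$. By Lemma \ref{dom}, $M_{T,x}(O)\le c\lambda^{-\alpha}$ for large $T$, with $c$ independent of $\lambda$. Hence $\mu(K)\le c\lambda^{-\alpha}$ for every $\lambda$, a contradiction.
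\end{demon}

\section{Invariant measures, orbit closures and sparse times}\label{seccor}

\begin{theo}\label{class}
Let $X$ be a homogeneous bundle over $X_0$. Every $U$-invariant ergodic Radon measure on $X$ is proportional to one of the following:
\begin{enumerate}
\item a measure $m_{xL}$, where $xL$ is a sub-bundle and $U\subset L$;
\item a homogeneous probability measure carried by $\pi^{-1}\E_P$;
\item the Lebesgue measure of a closed orbit $xU$, with $\pi(x)\notin\E$.
\end{enumerate}
According to whether $\pi(x)$ lies in $\E_R$, in $\E_P$ or outside $\E$, the closure of $xU$ is $xL\cap\pi^{-1}\E$ with $L$ as in Theorem \ref{equi}, a homogeneous subspace of finite volume, or $xU$ itself.
\end{theo}

\begin{demo}
An ergodic measure $\mu$ lives above one of the three invariant sets $\E_R$, $\E_P$ and $X_0\setminus\E$.

In the first case, by the ratio ergodic theorem \cite{Ho}, the ratios $M_{T,x}(f)/M_{T,x}(\varphi)$ converge to $\mu(f)/\mu(\varphi)$ for almost every $x$, whenever $f,\varphi\in C_c(X)$, $\varphi\ge0$ and $\mu(\varphi)>0$. Theorem \ref{equi} then shows that $\mu$ is proportional to $m_{xL}$. It also shows that every orbit above $\E_R$ is dense in the support of the corresponding measure $m_{xL}$.

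The set $\E_P$ is a union of compact $MN$-orbits, indexed by a cusp and a real parameter. An ergodic measure lives above one of them. The preimage of such an orbit is a homogeneous space of finite volume of $p^{-1}(MN)$. There, ergodic Radon measures are finite by a theorem of Dani, and Ratner's theorems apply; see \cite[\S1]{Sh2}.

Finally, $N$ acts freely and properly on $X_0\setminus\E$, and its orbits there are closed in $X_0$. This gives the last case.
\end{demo}

Proper sub-bundles need not come from the fibre alone. If $\Gamma_0$ is contained in a lattice $\Gamma'$ of $H$, the graph of $X_0\to\Gamma'\bs H$ is a sub-bundle of the product. For arithmetic fibres, the next statement shows that this cannot happen unless $\Gamma_0$ has algebraic eigenvalues.

\begin{coro}
Assume that $\Ad\gamma$ has a transcendental eigenvalue for some $\gamma\in\Gamma_0$. Let $Y=SL(n,\Z)\bs SL(n,\R)$, with any unipotent action $(u_t)$ of $\R^k$. Let $x\in\E_R$, and let $\varphi\in C_c(X_0)$ with $\int\varphi\,dm\ne0$. Then for every $y\in Y$ and $f\in C_c(Y)$,
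$$\frac{\int_{B_T}\varphi(xh_t)f(yu_t)\,dt}{\int_{B_T}\varphi(xh_t)\,dt}\longrightarrow\int f\,d\kappa_y\quad\text{as }T\to+\infty,$$
where $\kappa_y$ is the homogeneous probability measure on the orbit closure of $y$.
\end{coro}

\begin{demo}
Apply Theorem \ref{equi} to $(x,y)\in X_0\times Y$. Let $\fk l'$ be the projection of $\fk l$ to $\fk{sl}(n,\R)$, and $\fk f=\fk l\cap\fk{sl}(n,\R)$. Then $\fk l'/\fk f$ is a quotient of $\fk h$.

Suppose that it is isomorphic to $\fk h$. The stabilizer of $(x,y)$ in $L$ contains a pair $(\gamma_1,\gamma_2)$, where $\gamma_1$ is conjugate to a positive power of $\gamma$ and $\gamma_2$ is conjugate to an integer matrix. The eigenvalues of $\Ad\gamma_1$ are those of $\Ad\gamma_2$ on $\fk l'/\fk f$, so they are algebraic. This is excluded.

Hence $L=H\times F$, the group $F$ contains the $u_t$, and the limit measure is the product of $m$ with the invariant probability measure on $yF$. The orbit of $y$ is dense in $yF$ by Theorem \ref{class}, so this probability measure is $\kappa_y$.
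\end{demo}

Take for $\Gamma_0$ a generic Schottky subgroup of $PSL(2,\R)$. The times $|t|\le T$ at which $\varphi(xh_t)\ne0$ then have measure comparable to $T^\delta$, and $\delta>0$ can be as small as we wish. Along this one set of times, every orbit of every unipotent flow on a space of lattices has the limit distribution given by Ratner's theorem.

\end{document}
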